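\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}:}

\begin{document}

\title{Global controllability from rest of the Fujita equation, in arbitrarily small time, by controls localized on an arbitrarily small interior subdomain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the equation $u_t-\Delta u=|u|^{p-1}u+\mathbf 1_\omega v$ with Dirichlet conditions on a bounded domain of $\R^d$, $d\ge2$, in the range $1<p<1+2/d$. The control $v$ acts on any nonempty open set $\omega$. We prove that the system can be steered from rest, in any prescribed time, uniformly close to any state and exactly onto any free trajectory. In particular, every steady state and every blow-up solution can be produced from $\omega$. For the opposite sign of the nonlinearity this is classically false, and the general positive theory stops at growth $|s|\log^{3/2}|s|$. The proof uses the nonlinearity to transport the control. Expanding self-similar rings of alternating spikes leave $\omega$, collapse at a chosen time, and deposit prescribed point masses, from which new rings are launched. The unstable modes of a ring are adjusted at its launch, by means of an estimate whose constant does not depend on the number of spikes. Arbitrary large initial data are not covered.
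\end{abstract}

\section{Introduction}

\subsection{The controlled Fujita equation}

Let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. The system under study is
\begin{subequations}\label{sys}
\begin{align}
u_t-\Delta u&=f(u)+\mathbf 1_\omega v &&\text{in }(0,T)\times\Omega,\\
u&=0&&\text{on }(0,T)\times\partial\Omega,\\
u(0)&=u_0&&\text{in }\Omega.
\end{align}
\end{subequations}
Throughout the paper,
\begin{equation}\label{range}
f(s)=|s|^{p-1}s,\qquad d\ge 2,\qquad 1<p<1+\frac2d .
\end{equation}
In particular $p<2$, so that
\begin{equation}\label{holder}
|f'(s)-f'(s')|\le p|s-s'|^{p-1}.
\end{equation}

\noindent\textbf{Notation.} $C_0(\Omega)$ is the space of continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$, and $\|\cdot\|_r$ is the $L^r$ norm. Weak convergence of measures on $\Omega$ is tested against $C_0(\Omega)$. A solution with $v=0$ is called \emph{free}, and $\Phi_t(u_0)$ is its value at time $t$ as long as it exists. We set
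\[
\beta=\frac1{p-1},\qquad \sigma=2-d(p-1)\in(0,2),\qquad a=\frac\sigma2\in(0,1).
\]

\subsection{Main goal of the present paper}

We ask which states can be reached from $u_0=0$. The difficulty is that a large effect far from $\omega$ requires a much larger solution near $\omega$, and there a power nonlinearity dominates the equation.

For the absorbing equation $u_t-\Delta u=-f(u)+\mathbf 1_\omega v$ this is a true obstruction. Every solution starting from rest obeys the Keller--Osserman bound $|u(t,x)|\le C\dist(x,\omega)^{-2\beta}$, whatever the control; the failure of approximate controllability for such equations goes back to an example of Bamberger, see \cite{He}. For the even source $|u|^p$, the same bound holds for the negative part of $u$. Our goal is to show that for the odd source in \eqref{range} there is no obstruction at all.

\subsection{Qualitative orientation: past literature}

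\begin{enumerate}
\item[(i)] For globally Lipschitz nonlinearities, approximate controllability is due to Fabre, Puel and Zuazua \cite{FPZ}. Exact controllability to trajectories is due to Fursikov and Imanuvilov \cite{FI}. For superlinear terms their method gives a local result, recalled in Theorem \ref{local}.
\item[(ii)] Fern\'andez-Cara and Zuazua \cite{FZ} proved global results for growth $o(|s|\log^{3/2}|s|)$; see also Barbu \cite{Ba}. The paper \cite{FZ} also gives nonlinearities of growth $|s|\log^\alpha|s|$, $\alpha>2$, for which controllability fails. These examples are not odd sources. Le Balc'h \cite{LB} obtained null controllability in large time for $\alpha<2$ under a sign condition.
\item[(iii)] Without any growth condition, Coron and Tr\'elat \cite{CT} proved in one dimension that two steady states in the same connected component of the set of controlled steady states can be joined in large time.
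\item[(iv)] Lin and Zaag \cite{LZ} considered the control of blow-up points. For the linear heat equation with a feedback acting on $\omega$, a point of $\omega$ can be made the only blow-up point, and a point outside $\overline\omega$ cannot.
\end{enumerate}

\subsection{Comparison with prior work, and what is left open}

In contrast with (i) and (ii), the nonlinearity here is a power and the target is not small. In contrast with (iii), the dimension is at least two, the time is arbitrary, and the target need not be steady. No geometric condition is imposed on $\Omega$ or $\omega$. To our knowledge, density of the reachable set from an arbitrary interior region was not known for any power nonlinearity in dimension $d\ge2$.

We do not obtain full global controllability. The initial state must be zero, or belong to one of the classes in Theorem \ref{data}. Whether a control on $\omega$ can prevent the blow-up of an arbitrary large datum is left open, and so is the range $p\ge1+2/d$. The proof gives no useful bound on the cost.

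Several ingredients are classical. Passing through a large auxiliary trajectory is in the spirit of Coron's return method \cite{Co}. Rapidly decaying self-similar solutions go back to Haraux and Weissler \cite{HW}, and their variational construction to Escobedo and Kavian \cite{EK}. Concentration of least energy solutions was studied by Ni and Takagi \cite{NT}, and Wei and Yan \cite{WY} used the number of spikes on a circle as a large parameter. We also use the potential well method \cite{PS}, logarithmic convexity \cite{AN}, and Agmon's decay estimates \cite{Ag}. The new points are the use of collapsing rings as carriers of the control, and the uniform estimate of Theorem \ref{carl}.

\subsection{Some auxiliary results: well-posedness and local controllability}

\begin{thm}[\cite{We}, \cite{BC}]\label{wp}
Assume \eqref{range} and let $1\le r<\infty$. For $u_0\in L^r(\Omega)$ there is a unique local free solution which is continuous with values in $L^r$ and classical for $t>0$. On bounded sets of data the existence time is uniform, and on that time interval
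\begin{equation}\label{lip}
\|\Phi_t(u_0)-\Phi_t(\tilde u_0)\|_r+t^{d/2r}\|\Phi_t(u_0)-\Phi_t(\tilde u_0)\|_\infty\le C\|u_0-\tilde u_0\|_r .
\end{equation}
If $r\ge p$, uniqueness holds among all mild solutions in $C([0,T];L^r)$.
\end{thm}

\begin{lemma}\label{weak}
Let $g_n$ be bounded in $L^1(\Omega)$ and converge weakly, as measures, to $g\in C_0(\Omega)$. Then $\Phi_t(g_n)\to\Phi_t(g)$ uniformly on $\Omega$, for each small $t>0$.
\end{lemma}

\begin{proof}
By \eqref{lip} with $r=1$, all these solutions are bounded by $Ct^{-d/2}$ on a common interval. Hence $D_n(t)=\|\Phi_t(g_n)-\Phi_t(g)\|_1$ is uniformly bounded and satisfies
\[
D_n(t)\le\|e^{t\Delta}(g_n-g)\|_1+C\int_0^ts^{-d(p-1)/2}D_n(s)\,ds .
\]
The first term tends to zero for each $t>0$, and $d(p-1)/2<1$. By the lemmas of Fatou and Gronwall, $\limsup_nD_n(t)=0$. Now apply \eqref{lip} from time $t/2$.
\end{proof}

The next result is local exact controllability to trajectories. In this form it follows from the linear null controllability result with $L^\infty$ controls and the fixed point argument of \cite[Section 3]{FZ}.

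\begin{thm}[\cite{FI}, \cite{FZ}]\label{local}
For all $T,M>0$ there is $\delta>0$ with the following property. If $\bar u$ is a free solution with $|\bar u|\le M$ on $[0,T]$, and $\|u_0-\bar u(0)\|_\infty<\delta$, then some $v\in L^\infty((0,T)\times\omega)$ yields a bounded solution of \eqref{sys} with $u(T)=\bar u(T)$.
\end{thm}

\section{Main results}

\subsection{Orientation}

\step1 For each large integer $k$ there is a self-similar free solution on $\R^d$ that changes sign $2k$ times around an expanding circle and is exponentially small away from it (Section \ref{s3}). We call it a ring. Its radius is $R\sqrt t$, with $R$ independent of $k$.

\step2 An exponentially small perturbation makes the ring collapse at a chosen time, leaving a prescribed point mass (Section \ref{s4}).

\step3 Finitely many disjoint rings form an approximate solution in $\Omega$. Its errors would grow at a rate of order $k^2$. We remove them by changing only the initial datum, and only near the initial circles (Sections \ref{s5} and \ref{s6}).

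\step4 Point masses approximate any function weakly, including the initial datum of a further family of rings. A move of length $\delta$ takes time $\delta^2/R^2$, so a relay of many short moves crosses $\Omega$ as fast as we wish (Section \ref{s7}).

\subsection{Density of the free solutions issued from data supported in $\omega$}

\begin{thm}\label{dense}
Let $T>0$, $\varepsilon>0$ and $g\in C_0(\Omega)$. There are $u_0\in C_c^\infty(\omega)$ and $t\in[0,T]$ such that the free solution with datum $u_0$ exists on $[0,t]$ and $\|\Phi_t(u_0)-g\|_\infty<\varepsilon$.
\end{thm}

\subsection{Approximate controllability, exact controllability to trajectories, and prescribed blow-up, starting from rest}

\begin{thm}\label{main}
Let $T>0$ and $u_0=0$. Each of the following can be achieved in \eqref{sys} by a control $v\in L^\infty((0,T)\times\omega)$.
\begin{enumerate}
\item[(i)] Given $g\in C_0(\Omega)$ and $\varepsilon>0$: the solution is bounded and $\|u(T)-g\|_\infty<\varepsilon$.
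\item[(ii)] Given a bounded free solution $\bar u$ on $[0,T]$: the solution is bounded and $u(T)=\bar u(T)$.
\item[(iii)] Given a free solution $\bar u$ that blows up at a time $T^*$: for all $t<T$ close to $T$, one has $v(t)=0$ and $u(t)=\bar u(t-T+T^*)$.
\end{enumerate}
\end{thm}

By (ii), every steady state is reached exactly in any time. By (iii), every blow-up set and profile of the free equation is reproduced exactly, wherever it lies with respect to $\omega$.

\subsection{Other initial data}

Let $\mathcal B\subset C_0(\Omega)$ be the set of data whose free solution is global and tends uniformly to zero.

\begin{thm}\label{data}
The conclusions of Theorem \ref{main} also hold for $u_0\in C_0(\Omega)$ in the following two cases, with thresholds that do not depend on the target:
\begin{enumerate}
\item[(i)] $T>0$ is arbitrary and $\|u_0\|_\infty<\delta(T)$;
\item[(ii)] $u_0$ belongs to the closure of $\mathcal B$ and $T>T(u_0)$.
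\end{enumerate}
\end{thm}

\section{Self-similar rings}\label{s3}

From now on $k$ is a large integer and $A=k^{2\beta}$. Thus $A^{p-1}=k^2$, and $k^d=o(A)$ by \eqref{range}. The positive constants $c,C$ never depend on $k$, and all estimates are asserted for large $k$.

The substitution $u(t,x)=t^{-\beta}U(\tau,y)$, with $\tau=\log t$ and $y=x/\sqrt t$, turns the free equation on $\R^d$ into
\begin{equation}\label{sim}
U_\tau=\cL U+f(U),\qquad \cL=\Delta+\frac y2\cdot\nabla+\beta .
\end{equation}
The operator $\cL$ is self-adjoint in $L^2(K\,dy)$, where $K=e^{|y|^2/4}$. Write $y=(r\cos\vartheta,r\sin\vartheta,y'')$ with $y''\in\R^{d-2}$, and define a wedge and a circle by
\[
\Sigma_k=\Big\{r>0,\ |\vartheta|<\frac{\pi}{2k}\Big\},\qquad
\cC=\{r=R,\ y''=0\},\qquad R^2=\frac{4(p+1)}{p-1}-2d>0 .
\]
Let $H_k$ be the completion of $C_c^\infty(\Sigma_k)$ for the norm $(\int|\nabla v|^2K)^{1/2}$. For $v\in H_k$ set
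\[
\|v\|^2=\int_{\Sigma_k}v^2K,\qquad q(v)=\int_{\Sigma_k}(|\nabla v|^2-\beta v^2)K,\qquad J(v)=\int_{\Sigma_k}|v|^{p+1}K .
\]

\begin{thm}\label{ring}
There is a classical solution $W=W_k$ of $\cL W+f(W)=0$ on $\R^d$, odd across the walls of $\Sigma_k$ and positive in $\Sigma_k$, with the following properties.
\begin{enumerate}
\item[(i)] $W|_{\Sigma_k}\in H_k$, and $J_k:=J(W)=q(W)$ satisfies $c\le J_k/(A^{p+1}k^{-d})\le C$.
\item[(ii)] For all $v\in H_k$,
\begin{equation}\label{var}
q(v)\ge J_k\Big(\frac{J(v)}{J_k}\Big)^{2/(p+1)},\qquad q(v)\ge\frac{k^2}2\int_{\Sigma_k}\frac{v^2}{r^2}K .
\end{equation}
\item[(iii)] $|W|\le CA$ on $\R^d$, and for each $\eta>0$ there is $c>0$ such that
\begin{equation}\label{tail}
\sup_{\dist(y,\cC)\ge\eta}|W|+\int_{\dist(y,\cC)\ge\eta}W^2K\le e^{-ck}.
\end{equation}
\end{enumerate}
\end{thm}

The proof is in Appendix \ref{app}. No uniqueness or nondegeneracy of $W$ is needed. Splitting the integrals at $\dist(y,\cC)=1$, we deduce
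\begin{gather}
\|v\|^2\le Ck^{-2}q(v)+e^{-ck}\qquad\text{if }v\in H_k,\ |v|\le W,\label{poin}\\
1\le\|W\|^2\le Ck^{-2}J_k,\qquad \int_{\Sigma_k}W\ge cAk^{-d}.\label{sizes}
\end{gather}
The lower bounds in \eqref{sizes} follow from (i) and $|W|\le CA$. The ring is the free solution
\[
S_k(t,x)=t^{-\beta}W(x/\sqrt t).
\]

\section{Collapse of a ring onto a prescribed point mass}\label{s4}

We use two time scales, $h=k^{a-2}$ and $\ell=k^{a/2-2}$, so that $k^{-2}\ll\ell\ll h\ll k^{-1}$.

\begin{thm}\label{carrier}
Fix $m\ne0$ and $t_-\in(0,1)$. There are continuous functions $u_k$ on $[t_-,1]\times\R^d$ such that:
\begin{enumerate}
\item[(a)] $|\partial_tu_k-\Delta u_k-f(u_k)|\le e^{-ck^a}$;
\item[(b)] $|u_k|\le CA$, and for each $\eta>0$ one has $|u_k|\le e^{-ck}$ where $\dist(x/\sqrt t,\cC)\ge\eta$;
\item[(c)] $|u_k-(\operatorname{sign}m)S_k|\le1$ for $t\le1-3\ell$;
\item[(d)] $u_k(1)\to m\delta_{Re_1}$ weakly as measures, and $\|u_k(1)\|_1\to|m|$.
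\end{enumerate}
\end{thm}

\begin{proof}
Since $f$ is odd, we may assume $m>0$. We work with \eqref{sim} on $-h\le\tau\le0$. If $Y$ is bounded and $|Y_\tau-\cL Y|\le Ck^2|Y|$ on $[-h,\tau]\times\R^d$, then
\begin{equation}\label{smooth}
\|Y(\tau)\|_\infty\le C\Big(\|Y(-h)\|_\infty+k^d\sup_{[-h,\tau]}\|Y\|_1\Big).
\end{equation}
To see this, return to the variables $(t,x)$ and compare with the heat flow over the last time interval of length at most $k^{-2}$. Note also that $\|Y\|_1\le C\|Y\|_{L^2(K)}$.

\step1 \emph{Timing of the collapse.} For $\theta\in[0,1]$, let $U$ solve \eqref{sim} with $U(-h)=(1-\theta)W$. The solution keeps the symmetries of $W$, so it vanishes on the walls of $\Sigma_k$. In $\Sigma_k$ its datum is a supersolution. Hence $0\le U\le W$ there, and $U$ is nonincreasing in $\tau$. Put
\[
\xi(\tau)=\Big(\frac{J(U(\tau))}{J_k}\Big)^{1/(p+1)}\in[0,1].
\]
We have $\xi\equiv1$ for $\theta=0$ and $\xi\equiv0$ for $\theta=1$. By continuity we can fix $\theta$ so that $\xi(-\ell)=1/2$.

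Let $E=q/2-J/(p+1)$, $I=q-J$, and $e(\tau)=(E(W)-E(U(\tau)))/J_k$. The energy identities in $\Sigma_k$ are
\begin{equation}\label{energy}
J_k\,e'=\|U_\tau\|^2,\qquad \frac12\frac d{d\tau}\|U\|^2=-I(U).
\end{equation}
Let $\Theta(s)=s^2/2-s^{p+1}/(p+1)$. On $[0,1]$, the difference $\Theta(1)-\Theta(s)$ is comparable to $(1-s)^2$. By \eqref{var},
\[
I(U)\ge J_k\,\xi^2(1-\xi^{p-1}),\qquad e\le\Theta(1)-\Theta(\xi)\le C(1-\xi)^2 .
\]
Moreover $e(-h)=\Theta(1)-\Theta(1-\theta)\ge c\theta^2$.

For $\tau\le-\ell$ we have $\xi\ge1/2$. Since $I(U)\le\|W\|\,\|U_\tau\|$, estimate \eqref{sizes} gives
\[
e'\ge\frac{I(U)^2}{J_k\|W\|^2}\ge ck^2(1-\xi)^2\ge ck^2e .
\]
Thus $e(\tau)\le C\exp(ck^2(\tau+\ell))$ on $[-h,-\ell]$. By \eqref{energy} and the Cauchy--Schwarz inequality,
\[
\|U(\tau)-W\|\le\theta\|W\|+(hJ_ke(\tau))^{1/2}.
\]
Together with \eqref{smooth}, this yields
\begin{equation}\label{before}
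\theta\le e^{-ck^a},\qquad \|U(\tau)-W\|_\infty\le e^{-ck^{a/2}}\quad\text{for }\tau\le-2\ell .
\end{equation}

For $\tau\ge-\ell$ we have $\xi\le1/2$, so \eqref{var} gives $I(U)\ge(1-2^{1-p})q(U)$. By \eqref{poin} and \eqref{energy},
\[
\frac d{d\tau}\|U\|^2\le-ck^2\big(\|U\|^2-e^{-ck}\big).
\]
We integrate over $[-\ell,0]$ and sum over the $2k$ copies of the wedge, to obtain
\begin{equation}\label{after}
\|U(0)\|_{L^1(\R^d)}\le e^{-ck^{a/2}} .
\end{equation}

\step2 \emph{Choice of the mass.} For $\lambda\ge0$, let $U+Z$ be the solution of \eqref{sim} on $\R^d$ with $Z(-h)=\lambda W\mathbf 1_{\Sigma_k}$. Then
\begin{equation}\label{Zeq}
Z_\tau=\cL Z+\kappa Z,\qquad\kappa=\int_0^1f'(U+sZ)\,ds\ge0 .
\end{equation}
Hence $Z\ge0$. Its mass in the original variables, $M(\tau)=e^{(d/2-\beta)\tau}\int Z\,dy$, is nondecreasing.

Suppose that $M\le m$ on an interval $[-h,\tau_1]$ of existence. By \eqref{sizes}, $\lambda\le Ck^d/A$, so $Z(-h)\le Ck^d$. As long as $Z\le A$ we have $\kappa\le Ck^2$, and then \eqref{smooth} gives $Z\le Ck^d=o(A)$. By continuity,
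\begin{equation}\label{Zinf}
0\le Z\le Ck^d,\qquad 0\le\kappa\le Ck^2\qquad\text{on }[-h,\tau_1].
\end{equation}
Consider the set of $\lambda\ge0$ for which $Z$ exists on $[-h,0]$ and $M(0)<m$. It contains $0$, and it is bounded and relatively open. Fix $\lambda>0$ to be its supremum. By \eqref{Zinf} and continuous dependence, the corresponding $Z$ exists on $[-h,0]$ and satisfies \eqref{Zinf} there. By openness, $M(0)=m$.

\step3 \emph{Localization in space.} By \eqref{Zeq} and \eqref{Zinf},
\[
Z(\tau)\le e^{Ck^a}\,e^{(\tau+h)\cL}(W\mathbf 1_{\Sigma_k}).
\]
The wedge is thin, so \eqref{tail} shows that $W\mathbf 1_{\Sigma_k}$ is at most $e^{-ck}$ outside $B(Re_1,\eta/2)$, both in $L^\infty$ and in $L^2(K)$. The part inside this ball contributes at most $k^Ce^{-c/h}$ outside $B(Re_1,\eta)$. In $L^\infty$ this follows from the Gaussian kernel, and in $L^2(K)$ from the Davies--Gaffney estimate
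\[
\|\mathbf 1_Xe^{s\cL}\mathbf 1_{X'}\|\le e^{\beta s-\dist(X,X')^2/4s}.
\]
Since $a<1$, we conclude that for each $\eta>0$
\begin{equation}\label{Ztail}
\sup_{|y-Re_1|\ge\eta}Z+\int_{|y-Re_1|\ge\eta}Z^2K\le e^{-ck}\qquad\text{on }[-h,0].
\end{equation}
With \eqref{Zinf}, this also gives $\|Z(\tau)\|_{L^2(K)}\le k^C$.

\step4 \emph{Localization in time.} In this step, norms and inner products without a subscript are those of $L^2(\R^d,K\,dy)$. Let $L=\cL+f'(W)$ and $\rho=\kappa-f'(W)$, so that $Z_\tau=LZ+\rho Z$. By \eqref{holder}, \eqref{before} and \eqref{Zinf},
\[
|\rho|\le Ck^{d(p-1)}=Ck^{2-\sigma}\qquad\text{on }[-h,-2\ell].
\]
Consider the quotient $N=\langle LZ,Z\rangle/\|Z\|^2$, understood in the sense of forms. By \eqref{sizes},
\[
N(-h)=\frac{(p-1)J_k}{\|W\mathbf 1_{\Sigma_k}\|^2}\ge ck^2 .
\]
Furthermore,
\[
N'=\frac{2\|(L-N)Z\|^2+2\langle(L-N)Z,\rho Z\rangle}{\|Z\|^2}\ge-\frac12\|\rho\|_\infty^2 .
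\]
Since $hk^{4-2\sigma}=k^{2-3\sigma/2}=o(k^2)$, we get $N\ge ck^2$ on $[-h,-2\ell]$. Therefore $(\log\|Z\|)'\ge N-\|\rho\|_\infty\ge ck^2$ on this interval, and Step 3 gives
\[
\|Z(\tau)\|\le k^C\exp\big(ck^2(\tau+2\ell)\big).
\]
By \eqref{sizes} and \eqref{smooth},
\begin{equation}\label{Zearly}
\lambda\le e^{-ck^a},\qquad\|Z(\tau)\|_\infty\le e^{-ck^{a/2}}\quad\text{for }\tau\le-3\ell .
\end{equation}

\step5 \emph{Conclusion.} Let $\chi(\tau)$ increase smoothly from $0$ to $1$ on $[-h,-h+k^{-2}]$, with $|\chi'|\le Ck^2$. Let $u_k$ be the function $W+\chi\,(U+Z-W)$, written in the variables $(t,x)$. It is an exact solution outside the switching interval. On that interval $|U+Z-W|\le C(\theta+\lambda)A$, which gives (a). Property (b) follows from $|U|\le|W|$, \eqref{tail}, \eqref{Zinf} and \eqref{Ztail}. Property (c) follows from \eqref{before} and \eqref{Zearly}. Property (d) follows from \eqref{after}, \eqref{Ztail} and $M(0)=m$.
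\end{proof}

\section{A uniform estimate for the equation linearized about finitely many rings}\label{s5}

Fix $T_0>0$, an open set $D\subset\Omega$, and finitely many moving circles
\[
\cC_i(t)=x_i+\sqrt{s_i+t}\;O_i\,\cC,\qquad 0\le t\le T_0,
\]
where $s_i>0$ and $O_i$ is orthogonal. We call the family \emph{admissible} if the circles lie in $\Omega$ and are pairwise disjoint at each time, and if $\cC_i(0)\subset D$ for all $i$. For such a family, set
\[
y_i(t,x)=\frac{O_i^{-1}(x-x_i)}{\sqrt{s_i+t}},\qquad
\cT_i(\eta)=\{(t,x):0\le t\le T_0,\ \dist(y_i,\cC)\le\eta\}.
\]
Fix $\eta>0$ so small that the tubes $\cT_i(4\eta)$ are disjoint, lie in $[0,T_0]\times\Omega$, and have their initial slices in $D$. Let $D_0$ be the union of the initial slices of the $\cT_i(2\eta)$. We consider potentials
\begin{equation}\label{pot}
V=\sum_i\frac{V_i(y_i)}{s_i+t},\qquad 0\le V\le C_0k^2,
\end{equation}
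where each $V_i$ is continuous and supported in $\{\dist(\cdot,\cC)\le2\eta\}$.

\begin{thm}\label{carl}
Let $0<T_1\le T_0$, and let $b$ be measurable with $|b|\le C_0$ on $(0,T_1)\times\Omega$. Then every $\varphi\in H^1(0,T_1;L^2)\cap L^2(0,T_1;H^2\cap H^1_0)$ with $\varphi(T_1)=0$ satisfies
\begin{equation}\label{obs}
\int_0^{T_1}\!\!\int_\Omega\varphi^2\le C\int_0^{T_1}\!\!\int_\Omega|\varphi_t+\Delta\varphi+(V+b)\varphi|^2+Ck^2\int_{D_0}\varphi(0)^2 .
\end{equation}
The constant $C$ is independent of $k$, $V_i$, $b$ and $T_1$.
\end{thm}

A direct energy estimate would lose a factor $e^{Ck^2}$. We avoid this loss by differentiating along a flow that moves with the rings. Along that flow, $V$ and the Laplacian scale in the same way.

\begin{proof}
By density, we may assume that $\varphi$ is smooth.

\step1 \emph{The moving frame.} Fix a smooth function $\Psi(t,x)$, compactly supported in $[0,T_0]\times\Omega$, with $\Psi=|y_i|^2/4$ on $\cT_i(4\eta)$. Put
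\[
\cD=\partial_t+\nabla\Psi\cdot\nabla,\qquad\Delta_\Psi=\Delta+\nabla\Psi\cdot\nabla,\qquad H=\Psi_t+|\nabla\Psi|^2+\Delta\Psi .
\]
In this proof, spatial integrals, norms and inner products refer to the measure $e^\Psi dx$, for which $\Delta_\Psi$ is symmetric. We have $\frac d{dt}\int G=\int(\cD G+HG)$. On $\cT_i(4\eta)$,
\begin{equation}\label{scale}
\cD y_i=0,\qquad\cD V=-\frac V{s_i+t},\qquad2\nabla^2\Psi=\frac{\mathrm{Id}}{s_i+t}.
\end{equation}
Only the derivative of $V$ along the flow is used, and it exists because $\cD y_i=0$.

Let $\Lambda(t)=e^{\nu t}$, with $\nu\ge1$ to be chosen. Set $\psi=e^{\Lambda-\Psi}\varphi$ and $B=\Lambda'-\Delta_\Psi-V$. Then
\begin{equation}\label{conj}
-e^{\Lambda-\Psi}\big(\varphi_t+\Delta\varphi+(V+b)\varphi\big)=-\cD\psi+B\psi-(H+b)\psi .
\end{equation}
The quantity $Q=\langle B\psi,\psi\rangle=\int\big(|\nabla\psi|^2+(\Lambda'-V)\psi^2\big)$ satisfies
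\begin{equation}\label{Qprime}
Q'=2\langle B\psi,\cD\psi\rangle+\Lambda''\|\psi\|^2+\mathcal E,
\end{equation}
where
\[
\mathcal E=\int H\big(|\nabla\psi|^2+(\Lambda'-V)\psi^2\big)-2\int\nabla^2\Psi(\nabla\psi,\nabla\psi)-\int(\cD V)\psi^2 .
\]

\step2 \emph{The remainder.} For any fixed smooth function $\alpha$, integration by parts gives
\[
\int\alpha\big(|\nabla\psi|^2-V\psi^2\big)=\langle B\psi-\Lambda'\psi,\alpha\psi\rangle+\frac12\int(\Delta_\Psi\alpha)\psi^2 .
\]
Since $\Lambda'\ge1$, it follows that
\begin{equation}\label{cacc}
\Big|\int\alpha\big(|\nabla\psi|^2-V\psi^2\big)\Big|\le C_\alpha\big(\|B\psi\|\,\|\psi\|+\Lambda'\|\psi\|^2\big).
\end{equation}
Choose $\alpha$ equal to $H-1/(s_i+t)$ on $\cT_i(4\eta)$. By \eqref{scale},
\[
\mathcal E=\int\alpha\big(|\nabla\psi|^2-V\psi^2\big)+\int H\Lambda'\psi^2+\int\mathcal M(\nabla\psi,\nabla\psi),
\]
where the matrix $\mathcal M=(H-\alpha)\mathrm{Id}-2\nabla^2\Psi$ vanishes on the tubes $\cT_i(4\eta)$.

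Let $\zeta\ge0$ be smooth, equal to $0$ on the $\cT_i(2\eta)$ and to $1$ outside the $\cT_i(4\eta)$. The last integral is at most $C\int\zeta|\nabla\psi|^2=C\int\zeta(|\nabla\psi|^2-V\psi^2)$ in absolute value. Applying \eqref{cacc} to $\alpha$ and to $\zeta$, we obtain
\begin{equation}\label{rem}
|\mathcal E|\le\|B\psi\|^2+C\Lambda'\|\psi\|^2,
\end{equation}
with $C$ independent of $V$ and $\nu$.

\step3 \emph{Conclusion.} By \eqref{Qprime} and \eqref{rem},
\[
\|-\cD\psi+B\psi\|^2\ge\|B\psi\|^2-2\langle B\psi,\cD\psi\rangle\ge-Q'+(\Lambda''-C\Lambda')\|\psi\|^2 .
\]
Integrate over $(0,T_1)$. We have $Q(T_1)=0$ and $Q(0)\ge-C_0k^2\int_{D_0}\psi(0)^2$. Also $\Lambda''-C\Lambda'=\nu(\nu-C)e^{\nu t}$, so a fixed large $\nu$ absorbs the term $(H+b)\psi$ in \eqref{conj}. All weights are then bounded above and below independently of $k$, and \eqref{obs} follows.
\end{proof}

\section{Delivery of finitely many point masses by free solutions in $\Omega$}\label{s6}

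\begin{thm}\label{deliver}
Consider an admissible family of circles, points $z_i\in\cC_i(T_0)$, and real numbers $m_i\neq0$. There are data $u_0^k\in C_c^\infty(D)$ whose free solutions exist on $[0,T_0]$ and satisfy
\[
\Phi_{T_0}(u_0^k)\to\sum_im_i\delta_{z_i}\ \text{ weakly},\qquad
\limsup_{k\to\infty}\|\Phi_{T_0}(u_0^k)\|_1\le\sum_i|m_i| .
\]
\end{thm}

\begin{proof}
\step1 \emph{The approximate solution.} Put $t_i=s_i+T_0$. After composing $O_i$ with a rotation that preserves $\cC$, we may assume $y_i(T_0,z_i)=Re_1$. Let $u_{k,i}$ be given by Theorem \ref{carrier}, with mass $t_i^{\beta-d/2}m_i$ and with $t_-<s_i/t_i$. Let $\chi(y)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $\dist(y,\cC)\le\eta$ and to $0$ for $\dist(y,\cC)\ge2\eta$. Define
\[
\hat u(t,x)=\sum_i\chi(y_i)\,t_i^{-\beta}\,u_{k,i}\Big(\frac{s_i+t}{t_i},\frac{O_i^{-1}(x-x_i)}{\sqrt{t_i}}\Big).
\]
The summands have disjoint supports. Where the cutoffs vary, $u_{k,i}$ and its gradient are at most $e^{-ck^a}$, by (a), (b) and interior parabolic estimates. Hence
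\[
F_0:=\hat u_t-\Delta\hat u-f(\hat u)\qquad\text{satisfies}\qquad|F_0|\le e^{-ck^a}.
\]
Let $V$ be given by \eqref{pot} with $V_i=f'(\chi W)$, and let $T_1=T_0-3\ell\max_it_i$. By (c) and \eqref{holder}, the function $b=f'(\hat u)-V$ is bounded on $(0,T_1)\times\Omega$, uniformly in $k$. On all of $(0,T_0)\times\Omega$ we have $0\le f'(\hat u)\le Ck^2$.

\step2 \emph{A right inverse of the linearized operator.} Write
\[
P=\partial_t-\Delta-f'(\hat u),\qquad P^*=-\partial_t-\Delta-f'(\hat u),
\]
and let $F\in L^2((0,T_0)\times\Omega)$. By \eqref{obs}, the map
\[
(P^*\varphi,\ k\varphi(0)|_{D_0})\longmapsto\int_0^{T_1}\!\!\int_\Omega F\varphi
\]
is a linear functional of norm at most $C\|F\|_2$ on a subspace of $L^2((0,T_1)\times\Omega)\times L^2(D_0)$. The Riesz theorem in the closure of this subspace provides $w$ and $w_0\in L^2(D_0)$, both linear in $F$, such that
\[
\int_0^{T_1}\!\!\int_\Omega wP^*\varphi=\int_0^{T_1}\!\!\int_\Omega F\varphi+\int_{D_0}w_0\,\varphi(0),\qquad\|w\|_2+k^{-1}\|w_0\|_2\le C\|F\|_2 .
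\]
The operator $P^*$ maps the test functions of Theorem \ref{carl} onto $L^2$. Hence $w$ is the energy solution on $(0,T_1)$ of the Dirichlet problem $Pw=F$, $w(0)=w_0$.

We view this as the heat equation with source $F+f'(\hat u)w$. Its energy norm on $(0,T_1)$ is then at most $Ck^2\|F\|_2$. Now continue $w$ forward to $T_0$. Since $k^2(T_0-T_1)\le Ck^{a/2}$, Gronwall's lemma gives
\begin{equation}\label{inverse}
\sup_{[0,T_0]}\|w(t)\|_2+\|\nabla w\|_{L^2}+\|w\|_{L^{2p}}\le e^{Ck^{a/2}}\|F\|_2 .
\end{equation}
The last two norms on the left are space-time norms. We used that the energy space embeds in $L^{2+4/d}$ and that $2p<2+4/d$. Write $w=\mathcal GF$.

\step3 \emph{The exact solution.} Put $\mathcal N(w)=f(\hat u+w)-f(\hat u)-f'(\hat u)w$. By \eqref{holder} and H\"older's inequality,
\[
\|\mathcal N(w)-\mathcal N(\tilde w)\|_{L^2}\le C\big(\|w\|_{L^{2p}}+\|\tilde w\|_{L^{2p}}\big)^{p-1}\|w-\tilde w\|_{L^{2p}} .
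\]
Consider the map $F\mapsto-F_0+\mathcal N(\mathcal GF)$ on the ball of radius $2\|F_0\|_2$ in $L^2$. By \eqref{inverse}, its Lipschitz constant is at most $\exp(Ck^{a/2}-ck^a)$, which tends to zero. It therefore has a fixed point $F$.

The function $u=\hat u+\mathcal GF$ belongs to $C([0,T_0];L^2)$ and solves the free equation. Its datum is supported in the compact set $D_0\subset D$, and $\|u(T_0)-\hat u(T_0)\|_2\to0$. By Theorem \ref{wp} with $r=2$, the solution $u$ is classical for $t>0$. By the same theorem, we can replace its datum by an element of $C_c^\infty(D)$ while changing $u(T_0)$ by at most $1/k$ in $L^\infty$. The conclusion now follows from (d).
\end{proof}

\section{Proof of Theorem \ref{dense}: a relay of rings across the domain}\label{s7}

For $D\subset\Omega$ open, let $\cR(D,T)$ be the closure in $C_0(\Omega)$ of the set of all states $\Phi_t(u_0)$ with $u_0\in C_c^\infty(D)$ and $0\le t\le T$. We must show that $\cR(\omega,T)=C_0(\Omega)$. We use two properties.
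\begin{enumerate}
\item[(R1)] If $C_c^\infty(D')\subset\cR(D,T)$, then $\cR(D',T')\subset\cR(D,T+T')$. This is continuous dependence on the datum in $C_0(\Omega)$.
\item[(R2)] If $g\in C_0(\Omega)$ is the weak limit of an $L^1$-bounded sequence in $\cR(D,T)$, then $g\in\cR(D,T')$ for every $T'>T$. Indeed, Lemma \ref{weak} gives $\Phi_t(g)\in\cR(D,T')$ for small $t>0$, and $\Phi_t(g)\to g$ uniformly as $t\to0$.
\end{enumerate}
Bounded sets of measures are weakly metrizable, so (R2) also applies to iterated limits with a common $L^1$ bound.

\step1 \emph{One move.} Let the closed balls $\overline B(x_j,2\delta)$, $1\le j\le N$, be disjoint and contained in $\Omega$. For $0<\rho<\delta$, set
\[
D=\bigcup_jB(x_j,\rho),\qquad D'=\bigcup_j\Big\{z:\ \big||z-x_j|^2-\delta^2\big|<\frac{\rho^2}2\Big\}.
\]
We claim that
\begin{equation}\label{move}
C_c^\infty(D')\subset\cR(D,\delta^2/R^2).
\end{equation}

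Any $g\in C_c^\infty(D')$ is a weak limit of finite sums $\sum_im_i\delta_{z_i}$, with $z_i\in D'$ and $\sum_i|m_i|\le\|g\|_1$. After moving the points slightly, we may assume that those in the $j$-th shell have distinct distances to $x_j$.

Let $T_0=(\delta^2-\rho^2/2)/R^2$. To a point $z_i$ in the $j$-th shell, assign the circle centered at $x_j$, in a fixed plane through $x_j$ and $z_i$, whose squared radius at time $t$ is
\[
|z_i-x_j|^2-R^2(T_0-t).
\]
Its initial radius lies in $(0,\rho)$. Circles with the same center have distinct radii at all times, and circles with different centers stay in disjoint balls. The family is thus admissible. Since $T_0<\delta^2/R^2$, Theorem \ref{deliver} and (R2) give \eqref{move}.

\step2 \emph{Many short moves.} Call a configuration $X=(x_1,\dots,x_N)$ of distinct points of $\Omega$ \emph{accessible in time $T$} if $C_c^\infty(D)\subset\cR(\omega,T)$ for some open set $D$ containing all the $x_j$. Configurations in $\omega$ are accessible in time $0$.

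Suppose that $X$ is accessible in time $T$, and that the balls $\overline B(x_j,2\delta)$ are disjoint and contained in $\Omega$. Apply \eqref{move} with small $\rho$, and then (R1). It follows that every $X'$ with $|x_j'-x_j|=\delta$ for all $j$ is accessible in time $T+\delta^2/R^2$.

Since $d\ge2$, the configurations of $N$ distinct points form a connected open subset of $\Omega^N$. Join a configuration in $\omega$ to any given one by a polygonal path in this set, of length $l$. Divide the path into $n$ pieces of length $\delta=l/n$. For large $n$, the closed balls of radius $3\delta$ around the points of any configuration on the path are disjoint and contained in $\Omega$.

Each piece can be covered by two moves, because two points at distance at most $\delta$ are both at distance exactly $\delta$ from some third point. The total time is
\[
2n\,\frac{\delta^2}{R^2}=\frac{2l^2}{nR^2}\longrightarrow0 .
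\]
Hence every configuration is accessible in every positive time.

\step3 \emph{Conclusion.} By Step 2, every finite sum $\sum_jm_j\delta_{x_j}$ with $x_j\in\Omega$ is a weak limit of elements of $\cR(\omega,T/2)$ whose $L^1$ norms are at most $\sum_j|m_j|$. Every $g\in C_0(\Omega)$ is a weak limit of such sums, with $\sum_j|m_j|\le\|g\|_1$. By (R2), $g\in\cR(\omega,T)$. \qed

\begin{rmk}
The numbers of spikes are chosen in reverse order along the relay. Each family of rings must reproduce the datum of the next family to the accuracy that the latter requires. This is possible because the distance and the duration of a move do not depend on $k$.
\end{rmk}

\section{Proof of Theorems \ref{main} and \ref{data}: construction of the controls}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Theorem \ref{dense} gives $g_0\in C_c^\infty(\omega)$ and $t_0\le T/2$ with $\|\Phi_{t_0}(g_0)-g\|_\infty<\varepsilon$. Let $\chi$ be smooth, with $\chi(0)=0$ and $\chi(T-t_0)=1$. On $[0,T-t_0]$, the function $u=\chi(t)g_0$ solves \eqref{sys} with
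\[
v=\chi'g_0-\chi\Delta g_0-f(\chi g_0).
\]
This control is bounded and supported in $\omega$. Take $v=0$ afterwards.

(ii) By (i), we can bring the state arbitrarily close to $\bar u(T/2)$ at time $T/2$. Then apply Theorem \ref{local} on $[T/2,T]$.

(iii) Let $0<s<\frac12\min(T,T^*)$. Stay at rest until time $T-2s$. Use (ii) on $[T-2s,T-s]$ to reach $\bar u(T^*-s)$, and then take $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{data}]
It suffices to steer $u_0$ to zero before time $T$. In case (i), apply Theorem \ref{local} on $[0,T/2]$ with $\bar u=0$.

In case (ii), the free solutions with data near $u_0$ are uniformly bounded on a fixed short interval. Theorem \ref{local} therefore steers $u_0$ onto the free trajectory of a sufficiently close element of $\mathcal B$. Follow this trajectory until it is small, and then apply case (i).
\end{proof}

\appendix
\section{Proof of Theorem \ref{ring}: existence and concentration of the profile}\label{app}

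\step1 \emph{The minimization problem.} In terms of $z=K^{1/2}v$,
\[
q=q_0(z)+\Big(\frac d4-\beta\Big)\int z^2,\qquad q_0(z)=\int\Big(|\nabla z|^2+\frac{|y|^2}{16}z^2\Big),\qquad J=\int\varpi|z|^{p+1},
\]
where $\varpi=e^{-(p-1)|y|^2/8}$. The Poincar\'e inequality in the angle gives $\int|\nabla z|^2\ge k^2\int z^2/r^2$. Since $k^2/r^2+r^2/16\ge k/2$, we get
\begin{equation}\label{coer}
q_0(z)\ge\frac k2\int z^2,\qquad q=(1+O(1/k))\,q_0 .
\end{equation}
This proves the second inequality in \eqref{var}.

The form domain of $q_0$ embeds compactly in $L^{p+1}$, because the potential is confining and $p+1$ is subcritical. Hence $\mu_k=\inf q/J^{2/(p+1)}$ is attained at a nonnegative function. A multiple $W$ of it is a positive solution of $\cL W+W^p=0$ in $\Sigma_k$, with
\[
q(W)=J(W)=J_k=\mu_k^{(p+1)/(p-1)}.
\]
This proves the first inequality in \eqref{var}.

\step2 \emph{Concentration on $\cC$.} Let $\mu>0$ be the infimum of $\|\nabla z\|_2^2/\|z\|_{p+1}^2$ over test functions in the slab $\{|y_2|<\pi/2\}$. For the slab $\{|y_2|<\pi s/2\}$ the infimum is $\mu s^{-\gamma}$, where
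\[
\gamma=2-\frac{d(p-1)}{p+1}>0 .
\]
The function $G=\varpi^{2/(p+1)}r^\gamma$ tends to zero at infinity. It attains its maximum $G_*$ exactly where $y''=0$ and $r^2=2\gamma(p+1)/(p-1)=R^2$, that is, on $\cC$.

If $z$ is a test function in the first slab, then $z(k(y-Re_1)/R)$ is supported in $\Sigma_k$ for large $k$. Such functions give
\begin{equation}\label{upper}
\mu_k\le(1+o(1))\,\mu k^\gamma/G_* .
\end{equation}

Fix $\eta>0$ and let $\zeta=\varepsilon\min\{1,(\dist(y,\cC)-\eta/2)_+\}$. For small $\varepsilon>0$, the weight $\tilde\varpi=(1+\zeta)\varpi$ still satisfies $\sup\tilde\varpi^{2/(p+1)}r^\gamma=G_*$. Take a partition of unity $\sum_j\chi_j^2=1$ by translates of one smooth function, with supports $\mathcal O_j$ of diameter $\delta$. On $\Sigma_k\cap\mathcal O_j$ we have $|y_2|<\frac{\pi}{2k}\sup_{\mathcal O_j}r$. The triangle inequality in $L^{(p+1)/2}(\tilde\varpi\,dy)$ and the slab inequality therefore give
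\[
\Big(\int\tilde\varpi|z|^{p+1}\Big)^{\frac2{p+1}}
\le\sum_j\Big(\int\tilde\varpi|\chi_jz|^{p+1}\Big)^{\frac2{p+1}}
\le\frac{G_*+o_\delta(1)}{\mu k^\gamma}\sum_j\int|\nabla(\chi_jz)|^2 .
\]
The last sum is at most $\int|\nabla z|^2+C_\delta\int z^2$, which is at most $(1+C_\delta/k)\,q$ by \eqref{coer}. Letting $k\to\infty$ and then $\delta\to0$, we obtain, uniformly in $z$,
\begin{equation}\label{lower}
\Big(\int\tilde\varpi|z|^{p+1}\Big)^{\frac2{p+1}}\le(1+o(1))\frac{G_*}{\mu k^\gamma}\,q .
\end{equation}
By \eqref{upper} and \eqref{lower}, $\mu_k\sim\mu k^\gamma/G_*$. This proves (i), since $k^{\gamma(p+1)/(p-1)}=A^{p+1}k^{-d}$.

From now on $z=K^{1/2}W$, extended by zero outside $\Sigma_k$. The same two inequalities give $\int\tilde\varpi z^{p+1}\le(1+o(1))J_k$. Hence, for each $\eta>0$,
\begin{equation}\label{conc}
\int_{\dist(y,\cC)\ge\eta}\varpi z^{p+1}=o(J_k).
\end{equation}

\step3 \emph{Pointwise bounds.} For $y_0\in\R^d$, the function $Z(x)=A^{-1}z(y_0+x/k)$ is a nonnegative weak subsolution:
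\[
-\Delta Z\le(\varpi Z^{p-1}+1)Z .
\]
By (i) and $\varpi\le1$, the potential is bounded in $L^{(p+1)/(p-1)}(B_1)$, and $(p+1)/(p-1)>d/2$. The local maximum principle for subsolutions gives
\begin{equation}\label{moser}
\sup_{B_{1/2}}Z\le C\|Z\|_{L^2(B_1)}\le C\|Z\|_{L^{p+1}(B_1)} .
\end{equation}
Now $W^{p+1}=K^{-1}\varpi z^{p+1}$, and $\varpi(y_0)\le CK(y_0)^{1/2}\inf_{B(y_0,1)}\varpi$. Therefore, for $y_0\in\Sigma_k$,
\[
\Big(\frac{W(y_0)}A\Big)^{p+1}\le\frac{C\,K(y_0)^{-1/2}}{J_k}\int_{B(y_0,1/k)}\varpi z^{p+1}.
\]
Thus $W\le CA$. By \eqref{conc}, for each $\eta>0$ we also have
\begin{equation}\label{smallpot}
\sup_{\Sigma_k\cap\{\dist(y,\cC)\ge\eta\}}r^2W^{p-1}=o(k^2).
\end{equation}

\step4 \emph{Exponential decay.} Let $\phi=\min\{\eta,(\dist(y,\cC)-\eta)_+\}$ and $\psi=e^{\varepsilon k\phi}-1$, with a new small $\varepsilon>0$. Testing the equation for $z$ with $\psi^2z$ and using \eqref{coer}, we find
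\[
(1-o(1))\,q_0(\psi z)\le\int W^{p-1}\psi^2z^2+\int|\nabla\psi|^2z^2 .
\]
Recall that $q_0(\psi z)\ge k^2\int\psi^2z^2/r^2$. By \eqref{smallpot}, the first integral on the right is $o(1)\,q_0(\psi z)$.

In the second integral, $|\nabla\psi|^2\le2\varepsilon^2k^2(\psi^2+1)$, and $\nabla\psi$ is supported in $\{r\le R+2\eta\}$. For small $\varepsilon$, the part containing $\psi^2$ is absorbed on the left. Hence $q_0(\psi z)\le Ck^2\int z^2\le k^C$, and so
\[
\int_{\dist(y,\cC)\ge2\eta}z^2\le e^{-ck}.
\]
The first inequality in \eqref{moser} then gives $W\le z\le e^{-ck}$ at the points of $\Sigma_k$ with $\dist(y,\cC)\ge3\eta$.

\step5 \emph{Reflection.} Extend $W$ to the $2k$ copies of $\Sigma_k$ by odd reflection. The extension is bounded, lies in $H^1_{\rm loc}$, and solves the equation weakly off the axis $\{r=0\}$. The axis has codimension two, hence zero capacity. So $W$ is a weak solution on $\R^d$, and it is classical by elliptic regularity. Since $\eta$ is arbitrary, Steps 3 and 4 give (iii). \qed

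\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.
\bibitem{AN} S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967).
\bibitem{Ba} V. Barbu, Exact controllability of the superlinear heat equation, \emph{Appl. Math. Optim.} 42 (2000).
\bibitem{BC} H. Brezis, T. Cazenave, A nonlinear heat equation with singular initial data, \emph{J. Anal. Math.} 68 (1996).
\bibitem{Co} J.-M. Coron, \emph{Control and Nonlinearity}, American Mathematical Society, 2007.
\bibitem{CT} J.-M. Coron, E. Tr\'elat, Global steady-state controllability of one-dimensional semilinear heat equations, \emph{SIAM J. Control Optim.} 43 (2004).
\bibitem{EK} M. Escobedo, O. Kavian, Variational problems related to self-similar solutions of the heat equation, \emph{Nonlinear Anal.} 11 (1987).
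\bibitem{FPZ} C. Fabre, J.-P. Puel, E. Zuazua, Approximate controllability of the semilinear heat equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 125 (1995).
\bibitem{FZ} E. Fern\'andez-Cara, E. Zuazua, Null and approximate controllability for weakly blowing up semilinear heat equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).
\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{HW} A. Haraux, F. B. Weissler, Non-uniqueness for a semilinear initial value problem, \emph{Indiana Univ. Math. J.} 31 (1982).
\bibitem{He} J. Henry, \emph{\'Etude de la contr\^olabilit\'e de certaines \'equations paraboliques non lin\'eaires}, Th\`ese d'\'Etat, Universit\'e Paris VI, 1978.
\bibitem{LB} K. Le Balc'h, Global null-controllability and nonnegative-controllability of slightly superlinear heat equations, \emph{J. Math. Pures Appl.} 135 (2020).
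\bibitem{LZ} P. Lin, H. Zaag, Feedback controllability for blowup points of the heat equation, \emph{J. Math. Pures Appl.} 168 (2022).
\bibitem{NT} W.-M. Ni, I. Takagi, On the shape of least-energy solutions to a semilinear Neumann problem, \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{PS} L. E. Payne, D. H. Sattinger, Saddle points and instability of nonlinear hyperbolic equations, \emph{Israel J. Math.} 22 (1975).
\bibitem{WY} J. Wei, S. Yan, Infinitely many positive solutions for the nonlinear Schr\"odinger equations in $\R^N$, \emph{Calc. Var. Partial Differential Equations} 37 (2010).
\bibitem{We} F. B. Weissler, Local existence and nonexistence for semilinear parabolic equations in $L^p$, \emph{Indiana Univ. Math. J.} 29 (1980).
\end{thebibliography}

\end{document}
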